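\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}{Lemma}
\newcommand{\A}{\mathbb{A}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\diag}{\operatorname{diag}}

\title{Converse theorems for $\GL(n)$ without local factors at the bad places}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The converse theorems of Cogdell and Piatetski-Shapiro ask for a representation of $\GL_n$ at every place, and for functional equations with the exact local factors of these representations. For this reason their applications to functoriality rely on the multiplicativity and stability of $\gamma$-factors. We prove that, over a number field and for $n\geq 3$, no local information is needed at a given finite set of non-Archimedean places. It is enough that the partial $L$-functions satisfy the functional equation up to an arbitrary rational function, for twists lying in a single Bernstein component. We treat both twists from $\GL_{n-2}$ and twists from $\GL_{n-1}$ with restricted ramification. The proof applies two different multipliers from the Bernstein center to the two sides of the functional equation.
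\end{abstract}

\maketitle

\subsection*{Mathematics Subject Classification} Primary 11F70, 11F66, Secondary 22E55.

\section{Introduction}
In this article we show that the automorphy of an Euler product of degree $n\geq3$ follows from a crude functional equation for its twists, in which the factors at finitely many primes are left unidentified.

Let $F$ be a number field with ring of integers $\cO$ and adele ring $\A$, and let $\psi$ be a non-trivial character of $F\backslash\A$. Let $\Pi=\otimes_w\Pi_w$ be an irreducible admissible representation of $\GL_n(\A)$ with automorphic central character and convergent Euler product. For a cuspidal representation $\tau$ of a smaller general linear group, the complete $L$-function is called \emph{nice} if it is entire, bounded in vertical strips, and satisfies
$$\Lambda(s,\Pi\times\tau)=\varepsilon(s,\Pi\times\tau)\Lambda(1-s,\widetilde\Pi\times\widetilde\tau).$$
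Cogdell and Piatetski-Shapiro, extending the work of Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS1} on $\GL_3$, proved two kinds of converse theorem. In \cite{CPS2} they assume that the twists of rank at most $n-2$ which are unramified at a finite set $S$ of finite places are nice. They conclude that $\Pi$ agrees outside $S$ with an automorphic representation. In \cite{CPS1} they use twists of rank at most $n-1$ which are unramified outside a finite set. Booker and Krishnamurthy \cite{BK} completed the second theorem by showing that, over any number field, the twists unramified at all finite places suffice.

In all these theorems the functional equation must contain the local factors of an actual representation $\Pi_v$ of $\GL_n(F_v)$ at every place, including the places about which nothing is concluded. When one tries to transfer a cusp form $\pi$ from another group, no such $\Pi_v$ is available where $\pi$ ramifies. The established remedy, described in \cite[Sec.~3]{CPS3}, is to choose $\Pi_v$ at will and to twist by a highly ramified character. It requires two theorems on the local $\gamma$-factors of the other group: their \emph{multiplicativity} under parabolic induction, and their \emph{stability} under highly ramified twists. These have to be proved for each family of $L$-functions, and stability is a substantial problem by itself; see \cite{CKPS,CPSS}. For $n=2$, Booker \cite{Bo} and Agarwal and Krishnamurthy \cite{AK} have proved converse theorems in which the root numbers are not prescribed. We show that for $n\geq 3$ the local representations, multiplicativity and stability can all be dispensed with.

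To state the result we need some notation. Let $S$ be a non-empty finite set of finite places. Let $\Pi^S=\otimes_{w\notin S}\Pi_w$ be an irreducible admissible representation of $\GL_n(\A^S)$, the Archimedean places being included. We always assume that its Satake parameters and their inverses are $O(q_w^A)$ for some $A$. Let $m<n$, and let $\Omega$ be a connected component of the Bernstein variety of $\GL_m(F_S)$. Thus $\Omega$ is an irreducible affine variety whose points are supercuspidal supports. Denote by $\mathcal T(\Omega)$ the set of induced representations
$$\tau=\mathrm{Ind}(\tau_1\otimes\cdots\otimes\tau_r)$$
of $\GL_m(\A)$, with $\tau_i$ cuspidal and not necessarily unitary, such that the support of $\tau_S$ lies in $\Omega$. We write $\tau[s]$ for the support of $\tau_S\otimes|\det|^s$. Put
$$\Lambda^S(s,\Pi\times\tau)=\prod_{w\notin S}\prod_{i}L(s,\Pi_w\times\tau_{i,w}),$$
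and define $\varepsilon^S(s,\Pi\times\tau,\psi)$ in the same way. Given regular functions $z,z'$ on $\Omega$, we say that $\tau$ satisfies the \emph{crude functional equation} if the two sides of
\begin{equation}\label{crude}
z(\tau[s])\,\Lambda^S(s,\Pi\times\tau)=z'(\tau[s])\,\varepsilon^S(s,\Pi\times\tau,\psi)\,\Lambda^S(1-s,\widetilde\Pi\times\widetilde\tau),
\end{equation}
defined at first in opposite half-planes, continue to the same entire function, of finite order in each vertical strip.

\begin{thmA}
Let $n\geq3$ and $m=n-2$. Assume that the central character of $\Pi^S$ is the restriction of an idele class character $\omega$. Suppose that for one component $\Omega$ and one pair of non-zero regular functions $z,z'$ on $\Omega$, every $\tau\in\mathcal T(\Omega)$ satisfies the crude functional equation. Then there is an automorphic representation $\Pi'$ of $\GL_n(\A)$ with $\Pi'_w\simeq\Pi_w$ for all $w\notin S$.
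\end{thmA}

\begin{thmB}
Let $n\geq3$ and $m=n-1$. Assume that $\Pi_w$ is unramified for all finite $w\notin S$. Suppose that for one component $\Omega$ and one pair of non-zero regular functions $z,z'$ on $\Omega$, the crude functional equation holds for those $\tau\in\mathcal T(\Omega)$ which are unramified at all finite $w\notin S$. Then there is an isobaric automorphic representation $\Pi'$ of $\GL_n(\A)$ with $\Pi'_w\simeq\Pi_w$ for all but finitely many $w$.
\end{thmB}

The quotient $z'/z$ is an arbitrary non-zero rational function on $\Omega$. It need not be multiplicative, nor a product over the places of $S$. Theorem B involves no ramified non-Archimedean local factor at all, and it has no hypothesis on the central character. Its conclusion is slightly weaker than that of \cite{BK}, since the exceptional places are not specified. The two extreme choices of $\Omega$ give the following.

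\begin{cor*}
Let $\Pi^S$ be as in Theorem A. Its conclusion holds in each of the following cases.
\begin{enumerate}
\item There are non-zero rational functions $\gamma_v(X)$, $v\in S$, with the following property. For every cuspidal $\tau$ of rank at most $n-2$, unramified at $S$ with Satake parameters $x_{v,j}$, the function $\Lambda^S(s,\Pi\times\tau)$ is entire of finite order and equals
$$\prod_{v\in S}\prod_j\gamma_v(x_{v,j}q_v^{-s})\cdot\varepsilon^S(s,\Pi\times\tau,\psi)\,\Lambda^S(1-s,\widetilde\Pi\times\widetilde\tau).$$
\item There is a supercuspidal representation $\rho$ of $\GL_{n-2}(F_S)$ such that the crude functional equation holds, with fixed non-zero $z,z'$, for the cuspidal representations $\tau$ of $\GL_{n-2}(\A)$ for which $\tau_S$ is an unramified twist of $\rho$.
\end{enumerate}
\end{cor*}

Indeed, in the first case one takes the unramified component, clears denominators, and multiplies the equations for the $\tau_i$. In the second case every member of $\mathcal T(\Omega)$ is cuspidal. The theorem of \cite{CPS2} for non-empty $S$ is the first case with $\gamma_v(q_v^{-s})=\gamma(s,\Pi_v,\psi_v)$. We still need the exact factors at the Archimedean places, and we do not establish the analytic properties of any new $L$-function here.

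The framework is that of \cite{CPS1,CPS2}. There one attaches to a vector $\xi$ two series $U_\xi$ and $V_\xi$, invariant under two parabolic subgroups, and proves by spectral inversion that they agree on a large set. The Fourier expansion in Lemma 6 follows \cite{CPS2} (see also \cite{JL}), and the use of congruence subgroups goes back to \cite{CPS1}. Our departure is to compare $U_\xi$ with $V_{\xi'}$ for two \emph{different} vectors, obtained from one test function by applying the multipliers $z$ and $z'$. We lose control of the stabilizers of these vectors, but it suffices that the stabilizers are open. Multipliers have been used to cut out parts of the automorphic spectrum, for other purposes, by Lindenstrauss and Venkatesh \cite{LV} and by Beuzart-Plessis, Liu, Zhang and Zhu \cite{BLZZ}.

Section 2 collects the local theory. Section 3 introduces the two series, and Section 4 gives the spectral inversion. The vectors $\xi,\xi'$ are constructed in Section 5 and their series are compared in Section 6. Both theorems are proved in Section 7.

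\section{Preliminaries}
Throughout, $m$ is $n-2$ or $n-1$, and the hypotheses of Theorem A or Theorem B are in force accordingly.

\subsection{Subgroups}
Let $G=\GL_n$, with center $Z$. We embed $\GL_r$ in the upper left corner of $G$ and put $H=\GL_m$. Let $B_r=T_rN_r$ be the upper triangular Borel subgroup of $\GL_r$, and let $w_r$ be the antidiagonal permutation matrix. We regard $\psi$ as a character of $N_r$ in the usual way. We write $g^\iota={}^tg^{-1}$, $G^S=G(\A^S)$ and $G_\infty=G(F_\infty)$. The elementary matrices are denoted by $e_{ij}(t)$.

Let $P^1$ consist of the matrices with last row $(0,\dots,0,1)$, and let $Y$ be its unipotent radical. Let $Q^1$ consist of the matrices whose $(m+1)$-st column is that of the identity. Put $P=ZP^1$ and $Q=ZQ^1$. If $\alpha=\diag(1_m,w_{n-m})$, then $g\mapsto\alpha g^\iota\alpha$ maps $Q^1$ onto $P^1$. For $m=n-2$ we write
$$l(h,x,a)=\begin{pmatrix}h&0&0\\x&a&0\\0&0&1\end{pmatrix},\qquad h\in H,$$
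and we put $L=P\cap Q$. Every element of $L$ has the form $d\,y\,l(h,x,a)$ with $d\in Z$ and $y\in Y$. For $m=n-1$ we put $L=\{1\}$.

\subsection{Whittaker models}
For $w\notin S$ let $\Xi_w$ be the standard module with Langlands quotient $\Pi_w$. At the Archimedean places we take the Fr\'echet space of smooth vectors. The module $\Xi_w$ has a unique Whittaker functional up to scalars, and the map $\xi\mapsto W_\xi$ to its $\psi_w$-Whittaker model is injective \cite{JS1,CPS1}.

For $v\in S$ we let $\Xi_v$ be any irreducible supercuspidal representation of $G(F_v)$, with central character $\omega_v$ if $m=n-2$. It is only an auxiliary object, unrelated to $z$ and $z'$. Restriction of Whittaker functions identifies $\Xi_v$ with the Kirillov model $C_c^\infty(N_{n-1}(F_v)\backslash\GL_{n-1}(F_v),\psi_v)$ \cite{GK}. Put $\Xi=\Xi_S\otimes\Xi^S=\otimes_w\Xi_w$. For a Whittaker function $W$ on $\GL_r$ put $\widetilde W(g)=W(w_rg^\iota)$.

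We use the standard majorization \cite{JPSS1,JS2,J}. For $\xi\in\Xi_w$, $k$ in the maximal compact subgroup and $a_n=1$,
\begin{equation}\label{local}
|W_\xi(\diag(a_1,\dots,a_n)k)|\leq C_w\prod_{i=1}^{n-1}\phi_w(a_i/a_{i+1})\,|a_i/a_{i+1}|_w^{-A_w}.
\end{equation}
For finite $w$, the function $\phi_w$ is the indicator of a fractional ideal. For Archimedean $w$ and any $N$, one may take $\phi_w(t)=(1+|t|)^{-N}$, with $A_w$ independent of $N$ and $C_w$ a continuous seminorm of $\xi$. By Shintani's formula \cite{Sh} and our bound on the Satake parameters, for the normalized spherical vector at almost all $w$ the ideal is $\cO_w$, $C_w=1$, and $A_w$ is bounded. The same statements hold for $\widetilde W_\xi$.

\subsection{Local integrals}
For $h\in H$, locally or globally, define
$$\widehat W_\xi(h)=\widetilde W_\xi(h)\quad(m=n-1),\qquad \widehat W_\xi(h)=\int\widetilde W_\xi(l(h,x,1)\alpha)\,dx\quad(m=n-2),$$
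where $x$ runs over $F_w^m$ or $\A^m$. Let $\tau_w$ be an irreducible generic representation of $H(F_w)$, and let $W'$ lie in its $\psi_w^{-1}$-Whittaker model. Put
$$\Psi(s;\xi,W')=\int W_\xi(h)W'(h)|\det h|^{s-\frac{n-m}2}dh,\qquad
\widetilde\Psi(s;\xi,W')=\int \widehat W_\xi(h)\widetilde{W'}(h)|\det h|^{s-\frac{n-m}2}dh,$$
with integration over $N_m(F_w)\backslash H(F_w)$. By \cite{JPSS2,JS2,J} these integrals converge for large $\mathrm{Re}(s)$ and continue meromorphically. The quotient $e_w(s)=\Psi(s;\xi,W')/L(s,\Xi_w\times\tau_w)$ is entire, and
\begin{equation}\label{lfe}
\widetilde\Psi(1-s;\xi,W')=\omega_{\tau_w}(-1)^{n-1}\,\gamma(s,\Xi_w\times\tau_w,\psi_w)\,\Psi(s;\xi,W').
\end{equation}
For $w\notin S$ the local factors are those of $\Pi_w\times\tau_w$. For finite $w$ the function $e_w$ is a Laurent polynomial in $q_w^{-s}$, and it is $1$ for normalized unramified data. For Archimedean $w$ the integral $\Psi$ is bounded at infinity in vertical strips, so $e_w$ has finite order there by Stirling's formula.

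\subsection{The Bernstein center}
A regular function on a component of the Bernstein variety, extended by zero to the other components, acts on every smooth representation of $H(F_S)$. This action commutes with all intertwining maps, and on an irreducible representation it is the value of the function at the supercuspidal support \cite{Be}.

Let $\mathcal G=C_c^\infty(N_m(F_S)\backslash H(F_S),\psi_S)$. For an irreducible generic $\tau_S$ and $W'$ as above, put
$$I(s;f,W')=\int_{N_m(F_S)\backslash H(F_S)} f(h)W'(h)|\det h|^{s-\frac{n-m}2}dh,\qquad f\in\mathcal G.$$
This is a Laurent polynomial in the $q_v^{-s}$. It defines an intertwining map from $\mathcal G$ to the contragredient of $\tau_S\otimes|\det|^{s-(n-m)/2}$. The contragredient and the twist by $|\det|^{-(n-m)/2}$ induce automorphisms of the Bernstein variety. Hence each regular function $\zeta$ on $\Omega$ gives an $H(F_S)$-endomorphism $f\mapsto\zeta\star f$ of $\mathcal G$ such that, for all $\tau_S$, $W'$ and $s$,
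\begin{equation}\label{mult}
I(s;\zeta\star f,W')=\zeta(\tau[s])\,I(s;f,W').
\end{equation}
Here and below, functions on $\Omega$ are taken to be zero off $\Omega$.

\section{Whittaker series and estimates}
For $g=u\diag(a_1,\dots,a_r)k\in\GL_r(\A)$ in Iwasawa form, put $y_i(g)=|a_i/a_{i+1}|$, where $a_{r+1}=1$. We call a measurable function $\varphi$ on $\GL_r(\A)$ \emph{gauged} if $|\varphi|$ is left $N_r(\A)$-invariant and there is an $A_0$ such that, for all $M_1,\dots,M_r\geq A_0$,
\begin{equation}\label{gauge}
\sum_{t\in T_r(F)}|\varphi(tg)|\leq C(M_1,\dots,M_r)\prod_{i=1}^ry_i(g)^{-M_i}.
\end{equation}
Since $|\det g|=\prod_i y_i(g)^i$, this class is stable under multiplication by powers of $|\det|$.

\begin{lemma}
For $\xi\in\Xi$, the functions $W_\xi$ and $\widetilde W_\xi$ are gauged on $\GL_{n-1}(\A)$. If the finite part of $\xi$ is fixed, the constants may be taken to be continuous seminorms of $\xi_\infty$. The functions $W_\xi$ and $\widehat W_\xi$ are gauged on $H(\A)$.
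\end{lemma}
\begin{proof}
Multiply the bounds \eqref{local}, using a common exponent $A_w=A_1$, and put $\phi=\prod_w\phi_w$. For $M\geq1$ and $N$ large in terms of $M$ we have $\sum_{t\in F^\times}\phi(tb)\ll|b|^{-M}$ for all ideles $b$. With the product formula this gives \eqref{gauge} with $A_0=A_1+1$. Restriction to $H(\A)$ preserves the estimate.

It remains to treat $\widehat W_\xi$ when $m=n-2$. Let $X\geq1$ be the adelic norm of the row $(x,1)$, and let $g=l(h,x,1)\in\GL_{n-1}(\A)$. The norm of the wedge product of the last $j+1$ rows of $g$ lies between $1$ and $X$ times that of the last $j$ rows of $h$. Therefore
$$y_{n-1}(g)=X,\qquad X^{-2}\leq y_i(g)/y_i(h)\leq X^2\quad(i\leq m).$$
The right translate of $\widetilde W_\xi$ by $\alpha$ is $\widetilde W_{\alpha\xi}$. Apply \eqref{gauge} to it with $M_{n-1}=2(M_1+\dots+M_m)+K$. We obtain the required bound times $\int_{\A^m}X^{-K}dx$, which is finite for $K>m+1$.
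\end{proof}

Define
$$U_\xi(g)=\sum_{\gamma\in N_{n-1}(F)\backslash\GL_{n-1}(F)}W_\xi(\gamma g),\qquad
V_\xi(g)=\sum_{\gamma\in N_{n-1}(F)\backslash\GL_{n-1}(F)}\widetilde W_\xi(\gamma\alpha g^\iota).$$
Taking $M_i=Ci^2$ in \eqref{gauge}, with $C$ large, we dominate these sums by a Borel Eisenstein series on $\GL_{n-1}$ in its range of absolute convergence. So they converge absolutely and locally uniformly. We have $U_\xi(g)=U_{g\xi}(1)$ and $V_\xi(g)=V_{g\xi}(1)$. The functional $\xi_\infty\mapsto U_\xi(1)$ is continuous, and hence $U_\xi$ is smooth and of moderate growth on $G_\infty$.

The function $U_\xi$ is left invariant under $P^1(F)$, and $V_\xi$ under $Q^1(F)$. When $m=n-2$ both have central character $\omega$, so they are invariant under $P(F)$ and $Q(F)$ respectively. In that case we put
$$\mathbf PD(g)=\int_{Y(F)\backslash Y(\A)}D(yg)\psi^{-1}(y_{n-1,n})\,dy$$
for a left $Y(F)$-invariant function $D$. When $m=n-1$ we let $\mathbf P$ be the identity.

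\begin{lemma}
The $\psi$-Whittaker coefficient of $U_\xi$ is $W_\xi$. For $h\in H(\A)$,
$$\mathbf PU_\xi(h)=\sum_{\gamma}W_\xi(\gamma h),\qquad \mathbf PV_\xi(h)=|\det h|^{n-m-1}\sum_\gamma\widehat W_\xi(\gamma h^\iota),$$
where $\gamma$ runs over $N_m(F)\backslash H(F)$.
\end{lemma}
\begin{proof}
Integration of $U_\xi$ over $Y$ against $\psi^{-1}$ retains the terms for which $\gamma\in\GL_{n-1}(F)$ has last row $(0,\dots,0,1)$. These are indexed by $N_{n-2}(F)\backslash\GL_{n-2}(F)$. This gives the formula for $\mathbf PU_\xi$, and repeating the step column by column gives the first assertion.

The formula for $\mathbf PV_\xi$ needs proof only for $m=n-2$. The map $y\mapsto\alpha y^\iota\alpha$ carries $Y$ onto the abelian group of elements $e_{n-1,n}(t)\,l(1,x,1)$, with $t=-y_{n-1,n}$. The integral over $t$ retains the $\gamma$ with last row $(x_0,1)$, $x_0\in F^m$. These are the $\gamma'\,l(1,x_0,1)$ with $\gamma'\in N_m(F)\backslash H(F)$. The sum over $x_0$ unfolds the integral over $x$, and we get
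$$\mathbf PV_\xi(h)=\sum_{\gamma'}\int_{\A^m}\widetilde W_\xi\big(l(\gamma'h^\iota,xh^\iota,1)\alpha\big)\,dx.$$
A change of variable in $x$ produces the factor $|\det h|$.
\end{proof}

\section{An inversion lemma}
In this section an \emph{Eisenstein series} $E$ on $H(\A)$ is one built from a $K$-finite section of $\tau=\mathrm{Ind}(\tau_1\otimes\cdots\otimes\tau_r)$, with the $\tau_i$ cuspidal, with parameter in the cone of absolute convergence, and with every $\tau_w$ irreducible. Cusp forms are the case $r=1$. The irreducibility condition excludes only countably many hyperplanes of parameters. The $\tau_w$ are generic, and by local uniqueness
$$W_E(h)=\int_{N_m(F)\backslash N_m(\A)}E(uh)\psi(u)\,du$$
is a finite sum of products of local Whittaker functions. The Whittaker coefficient of $E(h^\iota)$ for the opposite character is $\widetilde{W_E}$.

\begin{lemma}
Let $\varphi,\varphi'$ be gauged functions on $H(\A)$ which transform on the left under $N_m(\A)$ by $\psi$ and $\psi^{-1}$ respectively. For every Eisenstein series $E$ the integrals
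$$J(s)=\int\varphi(h)W_E(h)|\det h|^s\,dh,\qquad J'(s)=\int\varphi'(h)\widetilde{W_E}(h)|\det h|^s\,dh$$
over $N_m(\A)\backslash H(\A)$ converge absolutely for large $\mathrm{Re}(s)$. Suppose that, for every $E$, the functions $J(s)$ and $J'(-s)$ continue to the same entire function, of finite order in each vertical strip. Then for almost all $h\in H(\A)$,
$$\sum_{\gamma\in N_m(F)\backslash H(F)}\varphi(\gamma h)=\sum_{\gamma\in N_m(F)\backslash H(F)}\varphi'(\gamma h^\iota).$$
\end{lemma}
\begin{proof}
Call the two sides $\theta(h)$ and $\theta'(h)$. Let $\|h\|$ be a height on $H(F)\backslash H(\A)$. We claim that, for each $M$ and all sufficiently large $\sigma$,
\begin{equation}\label{integrable}
\int_{H(F)\backslash H(\A)}\sum_\gamma|\varphi(\gamma h)|\,\|h\|^M|\det h|^\sigma\,dh<\infty .
\end{equation}
Unfold to $B_m(F)\backslash H(\A)$. The height and the modulus character are bounded by powers of $\prod_i(y_i+y_i^{-1})$. In \eqref{gauge} take $M_i=A_0$ where $y_i\leq1$, and take $M_i$ large in terms of $\sigma$ where $y_i>1$. As $|\det h|^\sigma=\prod_iy_i^{i\sigma}$, the claim follows. It holds equally for $\varphi'$.

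Since $E$ has moderate growth, this gives the absolute convergence. Unfolding shows that $J(s)$ and $J'(-s)$ are the integrals of $\theta E|\det|^s$ and $\theta'E|\det|^s$ over $H(F)\backslash H(\A)$, in their respective half-planes. Their common continuation is bounded on vertical lines far to the right and far to the left. By the Phragm\'en--Lindel\"of principle it is bounded in vertical strips.

Let $b\in C_c^\infty(\mathbb R_{>0})$ and $D=b(|\det|)(\theta-\theta')$. Expressing $b$ by Mellin inversion and shifting the contour, we find
$$\int_{H(F)\backslash H(\A)}D(h)E(h)\,dh=0 .$$
By \eqref{integrable}, $D$ is integrable against every power of the height. So this vanishing extends by continuity to all parameters in the cone of convergence.

Let $\kappa\in C_c^\infty(H(\A))$ be bi-$K$-finite. Then $D*\kappa$ is rapidly decreasing, hence square integrable, and it is again orthogonal to all $E$. The pseudo-Eisenstein series attached to cuspidal data are absolutely convergent integrals of such $E$, and they span a dense subspace of $L^2$ \cite[II.1]{MW}. Thus $D*\kappa=0$ for all $\kappa$ and $b$, which proves the lemma.
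\end{proof}

\section{Multipliers and test vectors}
We now construct the two vectors at the places of $S$.

\begin{lemma}
There are $\xi_S,\xi'_S\in\Xi_S$ with the following properties.
\begin{enumerate}
\item[(a)] $W_{\xi_S}(1)\neq0$.
\item[(b)] For every $l\in L(F_S)$, every irreducible generic $\tau_S$ and every $W'$ in its $\psi_S^{-1}$-Whittaker model, there is a Laurent polynomial $R(s)$ in the $q_v^{-s}$ such that
$$\Psi(s;l\xi_S,W')=z(\tau[s])R(s),\qquad\widetilde\Psi(1-s;l\xi'_S,W')=\omega_{\tau_S}(-1)^{n-1}z'(\tau[s])R(s).$$
\item[(c)] Let $m=n-2$ and $v\in S$, and let $\mathfrak c\subset F_v$ be a fractional ideal on which $\psi_v$ is non-trivial. Then the averages of $\xi_S$ and $\xi'_S$ over $e_{n-1,n}(\mathfrak c)$ are zero.
\end{enumerate}
\end{lemma}
\begin{proof}
We first define a linear map $f\mapsto\xi(f)$ from $\mathcal G$ to $\Xi_S$ by means of the Kirillov model. If $m=n-1$, we require that $W_{\xi(f)}=f$ on $H(F_S)$. If $m=n-2$, we require that
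$$W_{\xi(f)}(u\,l(h,x,a))=\psi(u)f(h)$$
for $u\in N_{n-1}(F_S)$, $x\in\prod_{v\in S}\cO_v^m$ and $a\in\prod_{v\in S}\cO_v^\times$, and that $W_{\xi(f)}$ vanish on the rest of $\GL_{n-1}(F_S)$. The elements listed are exactly those whose last row $(x,a)$ is integral with $a$ a unit. So the prescribed function is locally constant and compactly supported modulo $N_{n-1}(F_S)$.

In the Kirillov model $e_{n-1,n}(t)$ acts as multiplication by $\psi(at)$. Hence every $\xi(f)$ has the property in (c). Moreover, if $l=d\,y\,l(h_0,x,a)\in L(F_S)$, then
$$W_{\xi(f)}(hl)=\omega_S(d)\,\psi(y_{n-1,n})\,W_{\xi(f)}(l(hh_0,x,a)).$$
So for either value of $m$ there are a scalar $c_l$ and an element $h_0$, both independent of $f$, such that $W_{l\xi(f)}(h)=c_lf(hh_0)$ on $H(F_S)$. Since $\zeta\star{}$ commutes with right translation, \eqref{mult} gives
\begin{equation}\label{commute}
\Psi(s;l\,\xi(\zeta\star f),W')=\zeta(\tau[s])\,\Psi(s;l\,\xi(f),W')
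\end{equation}
for every regular function $\zeta$ on $\Omega$.

Next, the Rankin--Selberg factor $\gamma(s,\Xi_v\times\tau_v,\psi_v)$ is the product of the factors $\gamma(s,\Xi_v\times\rho,\psi_v)$, where $\rho$ runs over the supercuspidal support of $\tau_v$ \cite{JPSS2}. Each of these is a monomial in $q_v^{-s}$, because $\Xi_v$ and $\rho$ are supercuspidal of different ranks. Hence there is an invertible regular function $c$ on $\Omega$ such that
$$\prod_{v\in S}\gamma(s,\Xi_v\times\tau_v,\psi_v)=c(\tau[s])$$
whenever $\tau_S$ has its support in $\Omega$.

Choose a point of $\Omega$ where $z\neq0$. It is the support of an irreducible generic representation, so \eqref{mult} shows that $z\star f\neq0$ for some $f\in\mathcal G$. After translating $f$ we may assume that $(z\star f)(1)\neq0$. Put
$$\xi_S=\xi(z\star f),\qquad\xi'_S=\xi\big((z'/c)\star f\big).$$
Then (a) and (c) hold. Property (b), with $R(s)=\Psi(s;l\,\xi(f),W')$, follows from \eqref{commute} and \eqref{lfe}.
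\end{proof}

\section{Comparison of the two series}
Let $\xi^S\in\Xi^S$. If $m=n-2$ it is arbitrary. If $m=n-1$ we require it to be the normalized spherical vector at every finite place, with no condition at the Archimedean places. Put $\xi=\xi_S\otimes\xi^S$ and $\xi'=\xi'_S\otimes\xi^S$.

\begin{lemma}
For every $l\in L(F_S)$ we have $\mathbf PU_\xi(l)=\mathbf PV_{\xi'}(l)$.
\end{lemma}
\begin{proof}
Consider the functions
$$\varphi=W_{l\xi}\,|\det|^{-\frac{n-m-1}2},\qquad\varphi'=\widehat W_{l\xi'}\,|\det|^{-\frac{n-m-1}2}$$
on $H(\A)$, which are gauged by Lemma 1. We check the hypothesis of Lemma 3. By linearity and continuity we may assume that $\xi^S$ is a pure tensor. We may also replace $W_E$ by a product of local Whittaker functions. Then $J(s-\frac12)$ and $J'(\frac12-s)$ are the products of the local integrals $\Psi(s)$ and $\widetilde\Psi(1-s)$ respectively.

Put $e(s)=\prod_{w\notin S}e_w(s)$. By Lemma 4(b), \eqref{lfe} and the identity $\prod_w\omega_{\tau_w}(-1)=1$, we have
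\begin{align*}
J(s-\tfrac12)&=R(s)e(s)\cdot z(\tau[s])\,\Lambda^S(s,\Pi\times\tau),\\
J'(\tfrac12-s)&=R(s)e(s)\cdot z'(\tau[s])\,\varepsilon^S(s,\Pi\times\tau,\psi)\,\Lambda^S(1-s,\widetilde\Pi\times\widetilde\tau).
\end{align*}
The factor $R(s)e(s)$ is entire and of finite order in vertical strips. If $\tau\notin\mathcal T(\Omega)$, both expressions vanish. If $m=n-1$ and $\tau$ ramifies at a finite place $w\notin S$, they vanish as well: $\xi_w$ is fixed by $H(\cO_w)$, so $e_w=0$. In the remaining cases the crude functional equation \eqref{crude} applies.

Lemmas 2 and 3 now give $\mathbf PU_{l\xi}=\mathbf PV_{l\xi'}$ almost everywhere on $H(\A)$. Both sides are continuous, so they agree at the identity.
\end{proof}

\begin{lemma}
If $m=n-2$, then $U_\xi=V_{\xi'}$ on $G^S$. If $m=n-1$, then $U_\xi=V_{\xi'}$ on $G_\infty$.
\end{lemma}
\begin{proof}
For $m=n-1$ this is Lemma 5 applied to the translates of $\xi^S$ by $G_\infty$.

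Let $m=n-2$ and $D=U_\xi-V_{\xi'}$. This function is left $L(F)$-invariant. By Lemma 5, applied to the translates of $\xi^S$, the function $\mathbf PD$ vanishes on $L(F_S)G^S$. Fix $g\in G^S$. For $\beta\in F^{n-1}$ consider the Fourier coefficient
$$D_\beta(g)=\int_{Y(F)\backslash Y(\A)}D(yg)\,\psi^{-1}\Big(\sum_i\beta_iy_{i,n}\Big)dy,$$
and write $\beta=(x,a)$ with $a\in F$. If $a\neq0$, then $l(1,x,a)\in L(F)$ and
$$D_\beta(g)=\mathbf PD(l(1,x,a)g)=0.$$
If $a=0$, then $D_\beta$ is left invariant under $e_{n-1,n}(F_v)$ for $v\in S$. This group commutes with $g$, so $D_\beta(g)$ equals the average of $D_\beta(g\,e_{n-1,n}(t))$ over $t\in\mathfrak c$. That average is zero by Lemma 4(c). All the Fourier coefficients vanish, and therefore $D(g)=0$.
\end{proof}

\section{Main Theorems}
It remains to pass from Lemma 6 to automorphic forms. Choose an ideal $\fa\subset\cO$, whose prime divisors are exactly the places of $S$, such that the principal congruence subgroup $K_S(\fa)\subset G(F_S)$ fixes $\xi_S$ and $\xi'_S$. Put $\fb=\fa^2$. From now on the Archimedean vectors are $K_\infty$-finite.

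\subsection{Twists of rank $n-2$}
\begin{proof}[Proof of Theorem A]
Let $\Phi$ be the common restriction of $U_\xi$ and $V_{\xi'}$ to $G^S$. It is left invariant under $P(F)\cap K_S(\fa)$ and $Q(F)\cap K_S(\fa)$. Let $\cO_{(S)}$ be the ring of elements of $F$ which are integral at $S$. It is a semilocal principal ideal domain, and $\fa$ lies in its radical.

The two groups together contain the diagonal matrices congruent to $1$ modulo $\fa$. They also contain $e_{ij}(t)$ for $t\in\fa\cO_{(S)}$ and $(i,j)\neq(n,n-1)$. As $n\geq3$, we have
$$e_{n,n-1}(tt')=[e_{n,1}(t),e_{1,n-1}(t')].$$
By Gaussian elimination, every element of $G(F)\cap K_S(\fb)$ is a product of such a diagonal matrix and of elementary matrices with entries in $\fb\cO_{(S)}$. So $\Phi$ is invariant under $G(F)\cap K_S(\fb)$.

Weak approximation gives $G(\A)=G(F)K_S(\fb)G^S$, and we extend $\Phi$ by $\Phi(\gamma kg)=\Phi(g)$. This extension is smooth, $K$-finite and $\mathcal Z(\mathfrak g)$-finite, and it has moderate growth by Section 3. Thus it is an automorphic form.

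Since $N_n(\A)=N_n(F)\,(N_n(F_S)\cap K_S(\fb))\,N_n(\A^S)$, the functions $\Phi$ and $U_\xi$ agree on $N_n(\A)G^S$. By Lemma 2, the Whittaker coefficient of $\Phi$ on $G^S$ is $W_{\xi_S}(1)W_{\xi^S}$. By Lemma 4(a), the map $\xi^S\mapsto\Phi$ is therefore an equivariant embedding of $\Xi^S$ in the space of automorphic forms.

Take $\xi^S$ with non-zero image in $\Pi^S$. The $G(\A)$-module $\mathcal V$ generated by $\Phi$ is admissible \cite{BJ}. Let $\epsilon=\epsilon_S\otimes\epsilon^S$ be the idempotent of the Hecke algebra $\mathcal H$ given by a level and a finite set of $K_\infty$-types, chosen so that it fixes $\Phi$. The finite-dimensional space $\epsilon\mathcal V$ has $\epsilon^S\Pi^S$ as a subquotient over $\epsilon^S\mathcal H^S\epsilon^S$. So one of its simple subquotients over $\epsilon\mathcal H\epsilon$ has the form $M\otimes\epsilon^S\Pi^S$. The corresponding irreducible subquotient $\Pi'$ of $\mathcal V$ is automorphic, and $\Pi'_w\simeq\Pi_w$ for all $w\notin S$.
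\end{proof}

\subsection{Twists with restricted ramification}
\begin{proof}[Proof of Theorem B]
We may assume from the outset that $\psi_w$ is unramified for all finite $w\notin S$. Indeed, to add a place $w$ to $S$, we take the unramified component at $w$ and multiply \eqref{crude} by $L(s,\Pi_w\times\tau_w)^{-1}L(1-s,\widetilde\Pi_w\times\widetilde\tau_w)^{-1}$. These two factors and $\varepsilon(s,\Pi_w\times\tau_w,\psi_w)$ are non-zero regular functions on that component, so the hypothesis is preserved.

Let $\Phi$ be the common restriction of $U_\xi$ and $V_{\xi'}$ to $G_\infty$. It is left invariant under the elements of $P^1(\cO)$ and $Q^1(\cO)$ which are congruent to $1$ modulo $\fa$. Among them are all $e_{ij}(t)$ with $t\in\fa$, and the principal congruence subgroup $\GL_2(\cO,\fa)$.

Let $E_n(\cO,\fb)$ be the normal closure of the $e_{ij}(\fb)$ in the elementary group $E_n(\cO)$. For $n\geq3$, a theorem of Tits \cite{Ti} says that the group generated by the $e_{ij}(\fa)$ contains $E_n(\cO,\fa^2)$. The stable range theorem for Dedekind rings \cite{BMS} says that
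$$\GL_n(\cO,\fb)=\GL_2(\cO,\fb)\,E_n(\cO,\fb).$$
Hence $\Phi$ is invariant under $\GL_n(\cO,\fb)$.

Let $K(\fb)\subset G(\A_f)$ be the principal congruence subgroup of level $\fb$. Put $\mathcal U=F^\times F_\infty^\times\det K(\fb)$, an open subgroup of finite index in $\A^\times$. By strong approximation, $G(F)G_\infty K(\fb)=\det^{-1}(\mathcal U)$. We extend $\Phi$ to this set by $\Phi(\gamma gk)=\Phi(g)$, and by zero to the rest of $G(\A)$. As before, we obtain an automorphic form.

The form $\Phi$ agrees with $U_\xi$ on $P^1(F)G_\infty K(\fb)$. By strong approximation for $\mathrm{SL}_{n-1}\ltimes Y$, this set contains every element of $P^1(\A)G_\infty$ with determinant in $\mathcal U$. So Lemma 2 shows that the Whittaker coefficient of $\Phi$ satisfies
\begin{equation}\label{whit}
W_\Phi(hg_\infty)=\mathbf 1_{\mathcal U}(\det h)\,W_\xi(hg_\infty),\qquad h\in H(\A_f),\ g_\infty\in G_\infty.
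\end{equation}
By Lemma 4(a) we can fix $\xi_\infty$ and $g_\infty$ with $W_\xi(g_\infty)\neq0$.

We now extract a Hecke eigenform from $\Phi$. Let $\mathcal R$ be the tensor product of the spherical Hecke algebras at the finite places $w\notin S$. Let $T_{w,k}\in\mathcal R$ have as Satake transform the complete symmetric polynomial of degree $k$. For every right $G(\cO_w)$-invariant Whittaker function $W$ on $G(F_w)$,
$$(T_{w,k}W)(1)=q_w^{k(n-1)/2}\,W(\diag(\varpi_w^k,1,\dots,1)).$$
To see this, note that both sides are fixed finite combinations of the values of $W$ at dominant torus elements. They agree on Hecke eigenfunctions by \cite{Sh}, and the Schur polynomials are linearly independent.

Let $\mathcal B\subset\mathcal R$ be the linear span of the products $\prod_wT_{w,k_w}$ over distinct places. Expand $\mathbf 1_{\mathcal U}$ in the characters $\eta$ of $\A^\times/\mathcal U$, which are unramified outside $S$. Then \eqref{whit} gives
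\begin{equation}\label{hecke}
W_{T\Phi}(g_\infty)=\frac{W_\xi(g_\infty)}{[\A^\times:\mathcal U]}\sum_\eta\chi_\eta(T),\qquad T\in\mathcal B,
\end{equation}
where $\chi_\eta$ is the character of $\mathcal R$ attached to $\Pi^S\otimes\eta$.

By Harish-Chandra's finiteness theorem \cite{BJ}, the space $\mathcal R\Phi$ has finite dimension $d\geq1$. Let $\mathcal X$ be the finite set of characters of $\mathcal R$ occurring in it. Suppose that every member of $\mathcal X$ differs from $\chi_1$ at infinitely many places. Add to $\mathcal X$ those $\chi_\eta$ which do the same. The remaining $\chi_\eta$ agree with $\chi_1$ outside a finite set $S'$.

For each $\chi\in\mathcal X$ choose $d$ places outside $S'$ at which $\chi$ differs from $\chi_1$, using no place twice. At such a place $w$ there is a $k\leq n$ with $\chi(T_{w,k})\neq\chi_1(T_{w,k})$. Let $T\in\mathcal B$ be the product, over all the chosen places, of the elements
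$$\frac{T_{w,k}-\chi(T_{w,k})}{\chi_1(T_{w,k})-\chi(T_{w,k})}.$$
Then $T\in(\ker\chi)^d$ for every $\chi\in\mathcal X$, so $T\Phi=0$. On the other hand, each $\chi_\eta(T)$ is $0$ or $1$, and $\chi_1(T)=1$. This contradicts \eqref{hecke}.

So $\mathcal R\Phi$ contains a Hecke eigenform whose eigenvalues are those of $\Pi_w$ at all but finitely many $w$. An irreducible quotient of the module it generates is an automorphic representation with the same property. By Langlands \cite{La}, this is a constituent of a representation induced from cuspidal ones. Their isobaric sum is the required $\Pi'$.
\end{proof}

\end{document}
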